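\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{booklemma}{Book Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{rmk}{Remark}

\newcommand{\wt}{\widetilde}
\newcommand{\gG}{\Gamma}
\newcommand{\gl}{\lambda}
\newcommand{\actdim}{\operatorname{actdim}}
\newcommand{\obdim}{\operatorname{obdim}}
\newcommand{\updim}{\operatorname{updim}}
\newcommand{\geod}{\operatorname{gd}}
\newcommand{\cat}{\operatorname{CAT}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
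\newcommand{\ff}{\mathbb{F}}
\newcommand{\hh}{\mathbb{H}}

\begin{document}

\title{Action dimension is not a coarse invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent How small can a contractible manifold be if a given group acts properly on it? The answer, the \emph{action dimension}, is usually computed from the large scale geometry of the group. We show that large scale geometry determines it only up to the trivial factor of $2$. When $k$ is a power of $2$, there is a torsion-free hyperbolic group of action dimension $2k$ which is virtually a convex cocompact group of isometries of $\hh^{k+1}$. For $k\ge4$ there is also a torsion-free hyperbolic group, quasi-isometric to the fundamental group of a compact aspherical $(k+1)$-manifold, all of whose finite index subgroups have action dimension $2k$. We also show that action dimension is not additive under direct products.
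\smallskip

\noindent\textbf{AMS classification numbers}. Primary: 20F65, 20F67, 57S30. Secondary: 57Q35.
\end{abstract}

\section*{Introduction}

All groups $\gG$ whose action dimension we discuss have finite classifying spaces; in particular, they are torsion-free. Write $\geod\gG$ for the geometric dimension of $\gG$, and $\actdim\gG$ for the least $n$ such that $\gG$ acts properly on some contractible topological $n$-manifold. A $k$-complex is homotopy equivalent to a $2k$-manifold with boundary, so
\[
\geod\gG\le\actdim\gG\le 2\geod\gG .
\]
The problem is to locate $\actdim\gG$ in this interval.

The basic tool is due to Bestvina, Kapovich and Kleiner \cite{bkk}. They defined the \emph{obstructor dimension} $\obdim\gG$, by means of van Kampen obstructions at infinity, and the \emph{uniformly proper dimension} $\updim\gG$, by means of coarse embeddings in uniformly contractible manifolds. Both are quasi-isometry invariants, and
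\[
\obdim\gG\le\updim\gG\le\actdim\gG .
\]
This bound is sharp for lattices in semisimple Lie groups \cite{bf}. Avramidi, Davis, Okun and Schreve \cite{ados} showed that it is sharp for many right-angled Artin groups (RAAGs). In particular, for a RAAG $A$ with $\geod A\neq3$, it detects exactly when $\actdim A=2\geod A$. They observe that their lower bound passes to every group quasi-isometric to $A$. Further computations in the same spirit appear in \cite{dh,dls}.

These results suggest that action dimension might be a coarse invariant, at least up to a bounded error, or after passing to a subgroup of finite index. Some error is known to occur. Kapovich and Kleiner found groups with $\updim=3$ and $\actdim=4$, namely Baumslag--Solitar groups \cite{kk05} and an amalgam of surface groups which is virtually a $3$-manifold group \cite{kk00}. Hruska, Stark and Tran \cite{hst} studied such amalgams systematically. Schreve \cite{schreve} introduced an equivariant van Kampen obstruction and showed that $r$-fold products of examples of this kind do not act properly on contractible $3r$-manifolds. The question of how large $\actdim-\updim$ can be goes back to \cite{bkk}. As far as we know, no difference larger than $1$ had been established for torsion-free groups.

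We show that the difference can be as large as the trivial bounds allow.

\begin{mainthm}
Let $k\ge2$ be a power of $2$. In each of the following three situations there are groups $\gG$ and $\gG'$, with finite $k$-dimensional classifying spaces, such that
\[
\actdim\gG'=k+1\qquad\text{and}\qquad\actdim\gG=2k .
\]
\begin{enumerate}[\upshape(1)]
\item $\gG'$ is the RAAG $\zz^{k-1}\times F_{k+1}$, and it has finite index in $\gG$.
\item $\gG$ is hyperbolic, $\gG'$ has index $k$ in $\gG$, and $\gG'$ is a convex cocompact group of isometries of $\hh^{k+1}$.
\item (For $k\ge4$.) $\gG$ and $\gG'$ are hyperbolic and act freely and cocompactly on the same contractible complex, $\gG'$ is the fundamental group of a compact aspherical $(k+1)$-manifold with boundary, and every finite index subgroup of $\gG$ has action dimension $2k$.
\end{enumerate}
\end{mainthm}

\begin{cor}
For all constants $c<2$ and $b$ there is a torsion-free hyperbolic group $\gG$ such that every finite index subgroup of $\gG$ has action dimension greater than $c\cdot\updim\gG+b$.
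\end{cor}

The same is true with $\updim$ replaced by any other lower bound for action dimension which is a quasi-isometry invariant.

\begin{cor}
For $k\geq 2$ a power of $2$, there is a torsion-free hyperbolic group whose boundary embeds in $S^k$, but which acts properly on no contractible manifold of dimension less than $2k$.
\end{cor}

\begin{rmk}
The numbers in the Main Theorem cannot be improved. Suppose $\gG'$ acts properly on a contractible $(k+1)$-manifold, $k\ge3$, and is not the fundamental group of a closed aspherical manifold. Then it has cohomological dimension at most $k$. By \cite{gersten}, so does any $\gG$ quasi-isometric to it, and hence $\actdim\gG\le2k$. For $k=2$ our groups are of the type considered in \cite{kk00,hst}.
\end{rmk}

The method is as follows. A proper action of $\gG$ on a contractible $n$-manifold determines a monic polynomial of degree $n$ with coefficients in $H^*(\gG;\zz/2)$. This is an equivariant form of van Kampen's obstruction, in the tradition of Haefliger \cite{haefliger} and Schreve \cite{schreve}. Its coefficients depend on the unknown manifold, so we cannot compute it. Instead we force it to have many roots. Our groups are fundamental groups of several closed $k$-manifolds glued along a common hypersurface, and each normal line bundle of the hypersurface contributes a root. A cohomology ring has zero divisors, so many roots need not imply large degree. They do when the roots form a vector space whose nonzero elements have nonzero product.

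This obstruction disappears in a finite cover. To prove (3) we remove the relevant finite covers, without changing the universal cover, by attaching hyperbolic groups which are not residually finite.

Powers of Baumslag--Solitar groups have been the natural candidates for a large difference between $\actdim$ and $\updim$. When the parameters are odd, they turn out not to have one. In Section~\ref{s:products} we prove the following.

\begin{thm}[cf.~Theorem~\ref{t:bs}]
Let $m\ne n$ be positive odd integers and let $B=BS(m,n)$. Then $\actdim B=4$, but $\actdim B^r\le3r+2$.
\end{thm}

Two limitations should be noted. We obtain the extreme pair $(k+1,2k)$ only when $k$ is a power of $2$; for other $k$, see Remark~\ref{r:otherk} and Theorem~\ref{t:products}. Also, we do not know whether (3) can hold with $\gG$ residually finite.

Cohomology has $\zz/2$ coefficients throughout.

\numberwithin{equation}{section}

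\section{The van Kampen polynomial}\label{s:poly}

\paragraph{The polynomial of an action.}
Suppose $\gG$ acts properly on a contractible $n$-manifold $M$, $n\geq 1$. Passing to the interior, we may assume that $M$ has no boundary. Let $F(M)$ be the complement of the diagonal in $M\times M$. The group $\gG\times\zz/2$ acts on it, the second factor by exchanging coordinates. Identify $H^*(\gG\times\zz/2)$ with the polynomial ring $H^*(\gG)[t]$, where $t$ has degree $1$.

\begin{lemma}\label{l:poly}
There is a monic polynomial $e(t)\in H^*(\gG)[t]$ of degree $n$ which maps to zero in the Borel cohomology $H^*_{\gG\times\zz/2}(F(M))$.
\end{lemma}

\begin{proof}
By duality, the cohomology of the pair $(M\times M,F(M))$ is $\zz/2$, concentrated in degree $n$. So the Borel construction on this pair has a Thom class. Let $e$ be its image in
\[
H^n_{\gG\times\zz/2}(M\times M)=H^n(\gG\times\zz/2).
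\]
It vanishes on $F(M)$. Its restriction to the subgroup $\zz/2$ is $t^n$ or $0$. If it were $0$, the Gysin sequence would show that $H^*(\zz/2)$ injects into $H^*_{\zz/2}(F(M))$. This is impossible, since $\zz/2$ acts freely on $F(M)$ with quotient a $2n$-manifold. So $e$ is monic.
\end{proof}

For a real vector bundle $\xi$ of rank $d$ over a space $C$, put
\[
w_\xi(t)=t^d+w_1(\xi)t^{d-1}+\dots+w_d(\xi).
\]
This polynomial is multiplicative under direct sums. By the projective bundle theorem, it generates the kernel of the map $H^*(C)[t]\to H^*(\mathbb P(\xi))$ which sends $t$ to the class of the tautological line bundle. We identify a line bundle with its first Stiefel--Whitney class.

\paragraph{Books.}
Let $Y$ be the union of three rays with a common origin. Let $C$ be a closed, connected Riemannian $m$-manifold of nonpositive curvature, and let $H=\pi_1(C)$. Classes $\gl_1,\dots,\gl_j\in H^1(C)=\Hom(H,\zz/2)$ define an action of $H$ on $\wt C\times Y^j$: an element $h$ acts on $\wt C$ as a deck transformation, and it exchanges the first two rays of the $i^{th}$ copy of $Y$ exactly when $\gl_i(h)\neq0$.

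Suppose that $H\subset\gG$ and that $E$ is the universal cover of a finite classifying space for $\gG$, with an invariant length metric. A \emph{book of type $(\gl_1,\dots,\gl_j)$ with binding $C$} is a continuous $H$-equivariant map
\[
\iota:\wt C\times Y^j\to E
\]
such that $d(\iota x,\iota y)\to\infty$ as $d(x,y)\to\infty$.

\begin{booklemma}
If $\gG$ has such a book, then the image of $e(t)$ in $H^*(C)[t]$ is divisible by
\[
w_{TC}(t)\,t^j\,(t+\gl_1)\cdots(t+\gl_j).
\]
\end{booklemma}

\begin{proof}
Since $M$ is contractible, there is a $\gG$-equivariant map $f:E\to M$. The action on $E$ is cocompact and the action on $M$ is proper, so $f(x)\ne f(y)$ whenever $d(x,y)$ is sufficiently large.

Let $\Pi=\{u\in\rr^3\mid u_1+u_2+u_3=0\}$. Define $\rho:\Pi\to Y$ as follows: if $u_a\ge u_b\ge u_c$, where $\{a,b,c\}=\{1,2,3\}$, then $\rho(u)$ is the point of the $a^{th}$ ray at distance $u_a-u_b$ from the origin. This map is continuous and commutes with permutations of the indices. The point $\rho(-u)$ lies on the $c^{th}$ ray at distance $u_b-u_c$, so
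\begin{equation}\label{e:rho}
d(\rho(u),\rho(-u))=\max u_i-\min u_i .
\end{equation}
Let $H$ act on $\Pi^j$ through $\gl_1,\dots,\gl_j$, by exchanging the first two coordinates in each factor. A transposition acts on $\Pi$ as a reflection. Hence the quotient of $T\wt C\times\Pi^j$ by $H$ is the vector bundle
\[
\xi=TC\oplus\rr^j\oplus\gl_1\oplus\dots\oplus\gl_j .
\]
Define $\beta:T\wt C\times\Pi^j\to\wt C\times Y^j$ to be the exponential map on the first factor and $\rho$ on the others. For a tangent vector $v$ we have $d(\exp v,\exp(-v))=2|v|$. Together with \eqref{e:rho}, this shows that $d(\beta(z),\beta(-z))\to\infty$ uniformly as $|z|\to\infty$.

Let $S\subset T\wt C\times\Pi^j$ be the sphere bundle of a large radius. Then
\[
z\mapsto\bigl(f\iota\beta(z),\,f\iota\beta(-z)\bigr)
\]
is an $(H\times\zz/2)$-equivariant map $S\to F(M)$, where $\zz/2$ acts antipodally on $S$. The action on $S$ is free, with quotient $\mathbb P(\xi)$. By Lemma~\ref{l:poly}, $e(t)$ vanishes in $H^*(\mathbb P(\xi))$. So it is divisible by $w_\xi(t)$.
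\end{proof}

\paragraph{Counting roots.}
For a subspace $V\subset H^1(C)$, let $\delta(V)\in H^*(C)$ be the product of the nonzero elements of $V$. (This is the top Dickson invariant of $V$.)

\begin{theorem}\label{t:lower}
Let $V_1,\dots,V_j$ be subspaces of $H^1(C)$ with $\delta(V_1)\cdots\delta(V_j)\neq0$. Suppose $\gG$ has a book with binding $C$ of every type in $V_1\times\dots\times V_j$. Then
\[
\actdim\gG\ge\dim C+j+|V_1|+\dots+|V_j| .
\]
\end{theorem}

\begin{proof}
Put $f_V(t)=\prod_{\gl\in V}(t+\gl)$. Only the powers $t^{2^i}$ occur in $f_V$. This follows by induction on $\dim V$: if it holds for $V$, then $f_V$ is additive, and adjoining $\mu\notin V$ replaces $f_V$ by $f_V(t)^2+f_V(\mu)f_V(t)$. So the derivative of $f_V$ is its linear coefficient, that is,
\begin{equation}\label{e:derivative}
\sum_{\gl\in V}\ \prod_{\mu\in V-\{\gl\}}(t+\mu)=\delta(V).
\end{equation}

Suppose $\gG$ acts properly on a contractible $n$-manifold. Monic polynomials are not zero divisors. So the Book Lemma gives $e(t)=w_{TC}(t)\,t^j\,p(t)$ in $H^*(C)[t]$, where $p$ is monic of degree $n-\dim C-j$ and is divisible by $\prod_i(t+\gl_i)$ for every choice of $\gl_i\in V_i$. Multiply $p$ by the identities \eqref{e:derivative} for $V_1,\dots,V_j$ and expand. Every term on the left is divisible by $f_{V_1}\cdots f_{V_j}$. Hence this monic polynomial, of degree $\sum|V_i|$, divides $\delta(V_1)\cdots\delta(V_j)\,p(t)$. The latter is nonzero and has the same degree as $p$. Thus $\deg p\ge\sum|V_i|$.
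\end{proof}

\section{Gluing manifolds along a hypersurface}\label{s:gluing}

We treat flat and hyperbolic manifolds together. Let $\Lambda_m$ be the group of isometries of $\hh^m$ given by matrices over $\zz[\sqrt2]$ which preserve the form $-\sqrt2\,x_0^2+x_1^2+\dots+x_m^2$. It is a cocompact lattice. A \emph{standard} hyperbolic manifold will mean the quotient of $\hh^m$ by a torsion-free subgroup of finite index in $\Lambda_m$.

The next lemma is a variant of the geodesic embedding technique of Kolpakov, Reid and Slavich \cite{krs}.

\begin{lemma}\label{l:extend}
Let $C$ be a closed, connected flat (resp.\ standard hyperbolic) $m$-manifold, $m\geq 1$. Let $\gl\in H^1(C)$ and $w>0$. Then $C$ embeds as a totally geodesic hypersurface in a closed, connected flat (resp.\ standard hyperbolic) manifold $M$ so that
\begin{enumerate}[\upshape(a)]
\item the normal bundle of $C$ is $\gl$,
\item $C$ has an embedded tubular neighborhood of radius $w$, and
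\item the restriction $H^1(M)\to H^1(C)$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H=\pi_1(C)$. In the flat case, take $M=\wt C\times_HS^1$, where $H$ acts on a long circle through $\gl$, by a reflection. A fixed point of the reflection gives the required copy of $C$, which is a retract of $M$.

In the hyperbolic case, embed $H$ in $\Lambda=\Lambda_{m+1}$ by $h\mapsto h\oplus(-1)^{\gl(h)}$. It acts cocompactly on the hyperplane $\hh^m\subset\hh^{m+1}$, and it acts through $\gl$ on the normal direction. By \cite{bhw}, $\Lambda$ and $H$ are virtually compact special and quasiconvex subgroups of $\Lambda$ are separable. In particular, every finite index subgroup of $H$ is separable in $\Lambda$. We claim that $M=\hh^{m+1}/NH$ works for all sufficiently small finite index normal subgroups $N$ of $\Lambda$.

The closure of $H$ in the profinite completion $\widehat\Lambda$ is $\widehat H$. Virtually compact special groups are good in the sense of Serre \cite{schreve14,mz}. So $\widehat H$ has finite cohomological dimension, and is torsion-free. The nontrivial torsion elements of $\Lambda$ lie in finitely many conjugacy classes of $\widehat\Lambda$. The union of these classes is compact and misses $\widehat H$. Therefore it misses $NH$ for small $N$, and $M$ is a manifold.

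The elements $g\in\Lambda$ with $d(g\hh^m,\hh^m)\le2w$ form finitely many double cosets of $H$. For small $N$, the only one contained in $NH$ is $H$ itself. So $C$ embeds in $M$, and (a) and (b) hold. Finally, for small $N$ every homomorphism $H\to\zz/2$ vanishes on $N\cap H$, and hence extends to $NH$. This is (c).
\end{proof}

\paragraph{The binding.}
Let $k=2^r$, $r\ge1$.

\begin{lemma}\label{l:binding}
There is a closed, connected flat (resp.\ standard hyperbolic) $(k-1)$-manifold $C$ and a subspace $V\subset H^1(C)$ with $|V|=k$ and $\delta(V)\ne0$.
\end{lemma}

\begin{proof}
List the nonzero elements of $(\zz/2)^r$ as $v_1,\dots,v_{k-1}$. We construct $m$-manifolds $C_m$ of the given kind and linear maps $\phi_m:(\zz/2)^r\to H^1(C_m)$ with
\[
\langle\phi_m(v_1)\cdots\phi_m(v_m),[C_m]\rangle=1 .
\]
For $C_1$ take a circle. Given $C_m$, use Lemma~\ref{l:extend} to embed it in $C_{m+1}$ with normal bundle $\phi_m(v_{m+1})$. The class $\eta\in H^1(C_{m+1})$ dual to $C_m$ restricts to $\phi_m(v_{m+1})$. By (c), $\phi_m$ lifts to a linear map $\phi_{m+1}$ with $\phi_{m+1}(v_{m+1})=\eta$. Since $\eta\cap[C_{m+1}]=[C_m]$, the displayed equation holds for $m+1$. Let $C=C_{k-1}$. The equation shows that $\phi_{k-1}$ is injective and that its image $V$ has $\delta(V)\neq0$.
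\end{proof}

\paragraph{The complex $X$.}
Fix $C$ and $V$ as in Lemma~\ref{l:binding}, and fix $w>0$. For each $\gl\in V$, use Lemma~\ref{l:extend} to embed $C$ in a closed $k$-manifold $M_\gl$ with normal bundle $\gl$. Let $M_*$ be a second copy of $M_0$. Define $X$ to be the union of these $k+1$ manifolds, glued along $C$.

We have glued along locally convex subspaces. So $X$ is locally $\cat(0)$ in the flat case and locally $\cat(-1)$ in the hyperbolic case, and the lifts of $C$ and of the manifolds $M_\gl$, $M_*$ are convex in $\wt X$ (see \cite[Chapter II.11]{bh}). In particular, $X$ is a finite aspherical $k$-complex. Its fundamental group is the amalgam of the fundamental groups of the $k+1$ manifolds over $H=\pi_1(C)$.

\begin{proposition}\label{p:X}
For each $\gl\in V$, the group $\pi_1(X)$ has a book of type $\gl$ with binding $C$. Consequently, $\actdim\pi_1(X)=2k$.
\end{proposition}

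\begin{proof}
Consider the lifts $\wt M_\gl$ and $\wt M_*$ which contain the lift $\wt C$ stabilized by $H$. Each is a copy of $\rr^k$ or $\hh^k$, cut by $\wt C$ into two half-spaces. The group $H$ permutes the halves of $\wt M_\gl$ through $\gl$, and it preserves each half of $\wt M_*$. The union of $\wt M_\gl$ and one half of $\wt M_*$ is convex, and normal coordinates identify it equivariantly with $\wt C\times Y$. Its projections to $\wt C$ and to $Y$ do not increase distances. So it is a book.

Theorem~\ref{t:lower} gives $\actdim\pi_1(X)\ge(k-1)+1+k=2k$. The reverse inequality holds because $\dim X=k$.
\end{proof}

\section{Elements which die in all finite quotients}\label{s:nonrf}

This section is needed only for part (3) of the Main Theorem.

\begin{proposition}\label{p:nonrf}
There is a finite aspherical $2$-complex $Z$ with hyperbolic fundamental group, and an element $\gamma\ne1$ which lies in every finite index subgroup of $\pi_1(Z)$.
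\end{proposition}

We claim no priority for this statement. To the best of our recollection, a hyperbolic group which is not residually finite was announced in \cite{openai}, and the device of relator graphs whose vertex stars are lines in a finite geometry of even order comes from the construction of zero divisors there. We give a complete proof which does not depend on that work.

\paragraph{Lines.}
Let $q=2^h\geq 64$ and $P=\ff_q^{100}$. A \emph{line} means an affine line in $P$. The following observation is due to Guo, Kopparty and Sudan \cite{gks}.

\begin{lemma}\label{l:lines}
For $h$ large, the characteristic functions of the lines span a subspace of $\ff_2^P$ of dimension less than $|P|/4$.
\end{lemma}

\begin{proof}
We may compute the dimension over $\ff_q$. The monomials $x^a$ with $0\le a_i<q$ form a basis for the functions on $P$. Write each $a_i$ with $h$ binary digits. Call $a$ \emph{good} if there are seven consecutive places in which all the $a_i$ have digit $0$. Squaring the function $x^a$ rotates the digits cyclically. So if $a$ is good, then some power $(x^a)^{2^c}$ agrees with a monomial of total degree at most $100q/128<q-1$. A polynomial in one variable of degree less than $q-1$ has sum zero over $\ff_q$. Since squaring is additive and injective on $\ff_q$, it follows that $x^a$ has sum zero over every line.

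Thus the dimension in question is at most the number of exponents which are not good. Their proportion is at most $(1-2^{-700})^{\lfloor h/7\rfloor}$.
\end{proof}

Fix such a $q$.

\paragraph{The graph $\Theta$.}
In a directed graph with edges labeled by $P$, each path reads a word in the free group on $P$. A path is \emph{reduced} if it does not backtrack.

\begin{lemma}\label{l:graph}
There are an integer $j$ and a finite directed graph $\Theta=\bigsqcup_{s\in P}\Theta_s$, with edges labeled by $P$, such that
\begin{enumerate}[\upshape(a)]
\item each vertex is a source or a sink, and the labels of its edges are the points of a line, each occurring once,
\item $\Theta_s$ has an edge labeled $s$,
\item every cycle has length greater than $40j$, and
\item distinct reduced paths of length $5j$ read distinct words.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L\ge q^{99}$ be the number of lines through a point. Put $n=q^{80j}$ and $K=nL$. For each line, give each $\Theta_s$ exactly $n$ sources and $n$ sinks, each carrying $q$ half-edges labeled by the points of that line. In $\Theta_s$, each label then occurs on $K$ half-edges at sources and on $K$ half-edges at sinks. Match these by independent, uniformly random bijections. Properties (a) and (b) always hold.

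Call a set $B$ of compatible potential edges \emph{bad} if it forms a cycle of length at most $40j$, or if it has $2j$ elements and forms two reduced paths of length $j$ which read the same word. The probability that $B$ occurs is at most $(2/K)^{|B|}$. Give $B$ the weight $x_B=(8/K)^{|B|}$. We estimate the total weight of the bad sets which use a given half-edge.

At most $(Kq)^{l-1}$ potential cycles of length $l$ use it. So the cycles contribute at most $40j(8q)^{40j}/K\le40j\cdot8^{-40j}$.

At most $2j(Kq)^j$ potential paths of length $j$ use it. Now count second paths reading the same word. There are at most $|P|K$ choices for the first half-edge and $K$ for the last. There are at most $n$ choices for each of the $j-1$ interior vertices, because two distinct points lie on only one line. So the pairs of paths contribute at most
\[
2j(Kq)^j\cdot|P|K^2n^{j-1}\cdot(8/K)^{2j}=2j|P|\,nL^2\,(64q/L)^j\le2j|P|L^2q^{-17j}.
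\]

For $j$ large, the total weight at each half-edge is therefore at most $1/2$. Write $B'\sim B$ if the two sets use a common half-edge. Since $B$ uses $2|B|$ half-edges,
\[
x_B\prod_{B'\sim B}(1-x_{B'})\ \ge\ x_B\,2^{-2|B|}\ =\ (2/K)^{|B|}.
\]
This is the hypothesis of the Lov\'asz Local Lemma for independent random bijections \cite{ls,hs}. So there is a choice of bijections for which no bad set occurs. In particular, (c) holds.

Suppose that distinct reduced paths $p_1\cdots p_{5j}$ and $p'_1\cdots p'_{5j}$ read the same word. By (c), their union is a forest, so their common edges form a subpath of each. Since no bad set occurs, their initial segments of length $j$ share an edge, and so do their final segments of length $j$. If they crossed the common subpath in opposite directions, the sum of the two indices of a common edge would be constant, which is impossible. So the common edges satisfy $p'_a=p_{a+d}$ for a fixed $d$ with $|d|<j$, and this holds for all $a$ with $j\le a\le4j+1$. By (a), a path is determined by its word and any one of its indexed edges, so $d\ne0$. By symmetry, assume $d>0$. The word then has period $d$ in positions $j,\dots,4j+1$. Some multiple $d'$ of $d$ lies in $[j,2j)$. The subpaths of $p$ of length $j$ which start in positions $j$ and $j+d'$ form a bad set. This contradiction proves (d).
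\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:nonrf}]
For each $s\in P$, delete from $\Theta_s$ one edge labeled $s$, say from $u_s$ to $v_s$. Call the result $\Theta'$. All degrees in $\Theta$ are even, so $\Theta$ has no separating edge, and $u_s$ and $v_s$ lie in the same component of $\Theta'$.

Let $G$ be the group generated by $P$ whose relators are the words read along closed paths in $\Theta'$. By Lemma~\ref{l:graph}, $\Theta'$ satisfies Gromov's graphical $C'(1/6)$ condition. Hence $G$ is hyperbolic, it is the fundamental group of a finite aspherical $2$-complex $Z$, and each component of $\Theta'$ embeds isometrically in the Cayley graph of $G$ (see \cite{ollivier,gruber,gs}). Let $w_s\in G$ be read along a path from $u_s$ to $v_s$ in $\Theta'$. Its word length is at least $40j$, so $g_s=w_ss^{-1}$ is nontrivial.

We claim that some $g_s$ lies in every finite index subgroup. If not, there is a finite quotient $Q$ of $G$ in which all the $g_s$ are nontrivial. Consider the $\ff_2$-vector space with basis the edges $(x,s)\in Q\times P$ of the Cayley graph of $Q$. Let $W$ be the subspace spanned by the \emph{stars}
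\[
\sum_{s\in\ell}(x,s)\qquad\text{and}\qquad\sum_{s\in\ell}(xs^{-1},s),
\]
where $x\in Q$ and $\ell$ is a line. By Lemma~\ref{l:lines}, $\dim W<|P||Q|/2$.

Given $x\in Q$, map the component of $\Theta'$ containing $u_s$ to this Cayley graph, preserving labels and sending $u_s$ to $x$. Each of its vertices determines a star, using the full line which that vertex has in $\Theta$. Add these stars. Each edge of the component is counted twice, and only the two halves of the deleted edge remain. So
\[
(x,s)+(xg_s,s)\in W .
\]
For fixed $s$, these vectors span a space of dimension $|Q|-|Q/\langle g_s\rangle|\ge|Q|/2$. Different values of $s$ involve disjoint sets of basis vectors. Hence $\dim W\ge|P||Q|/2$, a contradiction.
\end{proof}

\section{Proof of the Main Theorem}

In each of the three cases, $\gG'$ will contain the fundamental group of a closed aspherical $k$-manifold as a subgroup of infinite index. A connected noncompact $k$-manifold has no homology in degree $k$, so $\actdim\gG'\ge k+1$. For $\gG'$ it will therefore suffice to construct an action in dimension $k+1$.

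\subsection{Finite extensions of RAAGs}

Let $X$ be the flat complex of Section~\ref{s:gluing} and let $\gG=\pi_1(X)$. By Proposition~\ref{p:X}, $\actdim\gG=2k$. By construction, $X$ is a bundle over $C$ whose fiber is a wedge of $k+1$ circles, and its monodromy is finite. Since $C$ is finitely covered by a torus, $\gG$ has a finite index subgroup $\gG'=\zz^{k-1}\times F_{k+1}$. This subgroup acts properly on $\rr^{k-1}\times\hh^2$, which proves (1).

\subsection{Finite extensions of convex cocompact groups}\label{ss:kleinian}

Let $X$ be the hyperbolic complex of Section~\ref{s:gluing}. The group $G=\pi_1(X)$ is hyperbolic, and $\actdim G=2k$. By Lemma~\ref{l:extend}(c), the surjection $H\to\Hom(V,\zz/2)$ extends over each factor of the amalgam, and hence over $G$. Let $G'$ be the kernel of an extension, and let $X'\to X$ be the corresponding $k$-fold cover.

The space $X'$ is a union of closed hyperbolic $k$-manifolds $M'$. Exactly $k+1$ of them pass through each component $C'$ of the preimage of $C$, and $C'$ has trivial normal bundle in all of them. Let $\pi_1(C')$ act on $\hh^{k+1}$, preserving $\hh^{k-1}$ and acting trivially on its normal directions. A tube about $C'$ in the quotient has the form $C'\times D^2$. Choose $k+1$ equally spaced diameters of $D^2$. Identify the tubular neighborhood of $C'$ in each $M'$ with the totally geodesic hypersurface over one of these diameters. Thicken each $M'$ to $M'\times[-\varepsilon,\varepsilon]$, with the hyperbolic metric $\cosh^2(y)\,g_{M'}+dy^2$, and let these thickenings overlap in the tubes as prescribed. For small $\varepsilon$, the result is a compact hyperbolic $(k+1)$-manifold $N$, with corners, which deformation retracts to $X'$. Note that $\partial N$ contains a parallel copy of each $C'$.

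The developing map of $N$ restricts to a $G'$-equivariant map $\wt X\to\hh^{k+1}$. It sends a geodesic to a broken geodesic, which breaks only on crossing a lift of $C$. The angles at the breaks are at least $\pi/(k+1)$, and consecutive breaks are at least $2w$ apart. If $w$ is large compared with $k$, such broken geodesics are uniform quasigeodesics. Then $\wt X\to\hh^{k+1}$ is a quasi-isometric embedding. Since $G'$ is torsion-free, it acts faithfully and convex cocompactly on $\hh^{k+1}$. Taking $\gG=G$ and $\gG'=G'$ proves (2).

\subsection{Removing the finite covers}

Keep the notation of Section~\ref{ss:kleinian}, assume $k\ge4$, and let $Z$ and $\gamma$ be as in Proposition~\ref{p:nonrf}.

Since $H\cap G'$ is a proper subgroup of $H$, the group $H$ is generated by finitely many elements outside $G'$. Replace each of them by a generator of the maximal cyclic subgroup of $G$ which contains it. The new element is still outside $G'$. It still lies in $H$, because its axis lies in only one lift of $C$. Discarding repetitions, we obtain $z_1,\dots,z_l\in H-G'$ which generate pairwise nonconjugate maximal cyclic subgroups of $G$, and whose normal closure in $G$ contains $H$. Represent the $z_i$ and $\gamma$ by edge loops in triangulations of $X$ and $Z$. Each $z_i$ has order $2$ in $G/G'$. So the pullback of $X'\to X$ to the loop $z_i$ is a union of circles, each covering it twice. Call these the \emph{elevations} of $z_i$.

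\paragraph{The two groups.}
Form a complex $U$ from two copies of $X$ and copies $Z_1,\dots,Z_l$ of $Z$. For each $i$, join the loop $\gamma$ in $Z_i$ to the loop $z_i$ in each of the two copies of $X$ by an annulus.

Form a complex $U'$ from $X'$ and one copy of $Z$ for each elevation of each $z_i$. Join the elevation to the loop $\gamma^2$ in its copy of $Z$ by an annulus, namely the double cover of the annulus used for $z_i$ in $U$.

Both are graphs of aspherical spaces with $\pi_1$-injective attaching maps. So they are finite aspherical $k$-complexes. Put $\gG=\pi_1(U)$ and $\gG'=\pi_1(U')$.

\begin{lemma}\label{l:same}
The universal covers of $U$ and $U'$ are isomorphic, and $\gG$ and $\gG'$ are hyperbolic.
\end{lemma}

\begin{proof}
Parametrize the loops $z_i$ and $\gamma$ by $\rr/\zz$. Each coset of $\langle z_i\rangle$ in $G$ gives a \emph{$z_i$-line} $\rr\to\wt X$, well defined up to integer translation of the parameter. In the same way we have \emph{$\gamma$-lines} in $\wt Z$.

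Each of the two universal covers is a tree of copies of $\wt X$ and $\wt Z$, joined by strips, in which every copy of $\wt Z$ carries an index $i$. In both, the following rules hold.
\begin{itemize}
\item Each $z_i$-line in a copy of $\wt X$ bounds one strip, which leads to a $\gamma$-line in a copy of $\wt Z$ of index $i$.
\item Each $\gamma$-line in a copy of $\wt Z$ of index $i$ bounds two strips, each of which leads to a $z_i$-line.
\item Each strip matches the parameters of its two lines up to an integer translation.
\end{itemize}
In $\wt U$ the two strips come from the two copies of $X$. In $\wt U'$ they come from the two cosets of $\langle\gamma^2\rangle$ in $\langle\gamma\rangle$. The group $G$ is transitive on $z_i$-lines with a chosen integer point, and $\pi_1(Z)$ is transitive on $\gamma$-lines with a chosen integer point. So an identification of one copy of $\wt X$ in $\wt U$ with one in $\wt U'$ extends, one vertex of the tree at a time, to an isomorphism.

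In the graph of groups for $\gG'$, every edge meets the vertex $G'$, and the edge groups are pairwise nonconjugate maximal cyclic subgroups of $G'$. So the splitting is acylindrical, with quasiconvex edge groups, and $\gG'$ is hyperbolic by \cite{bf92}. The group $\gG$ is quasi-isometric to $\gG'$, so it is hyperbolic as well.
\end{proof}

\begin{lemma}
$\gG'$ is the fundamental group of a compact aspherical $(k+1)$-manifold.
\end{lemma}

\begin{proof}
Each elevation is homotopic into some $C'$, and hence into $\partial N$. By general position, the elevations are represented by disjoint embedded circles in $\partial N$. These circles preserve orientation: each is homotopic to a loop in some $M'\times[-\varepsilon,\varepsilon]$ which projects to the square of a loop in one of the manifolds making up $X$.

Let $R$ be a regular neighborhood of $Z$ in $\rr^{k+1}$. Since $k+1\ge5$, such an $R$ exists and $\pi_1(\partial R)\to\pi_1(R)$ is onto. Represent $\gamma^2$ by an embedded circle in $\partial R$. For each elevation, glue a copy of $R$ to $N$ along neighborhoods $S^1\times D^{k-1}$ of the two circles. The resulting manifold is homotopy equivalent to $U'$.
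\end{proof}

\begin{lemma}
Every finite index subgroup $\gG_1$ of $\gG$ has action dimension $2k$.
\end{lemma}

\begin{proof}
Identify $G$ with the fundamental group of the first copy of $X$ in $U$. In $\gG$, the element $z_i$ is conjugate to $\gamma\in\pi_1(Z_i)$, so it dies in every finite quotient. Hence so does $H$, and $H\subset\gG_1$.

The inclusion $\wt X\to\wt U$ is $G$-equivariant, and $G$ acts cocompactly on $\wt X$ and properly on $\wt U$. So points far apart in $\wt X$ are far apart in $\wt U$. The books of Proposition~\ref{p:X} are therefore books for $\gG_1$. Theorem~\ref{t:lower} gives $\actdim\gG_1\ge2k$, and equality holds because $\dim U=k$.
\end{proof}

These three lemmas prove (3). The first corollary in the Introduction follows, because $\updim\gG=\updim\gG'\le k+1$. The second follows from (2), because there the boundary of $\gG$ is the limit set of $\gG'$.

\begin{remark}\label{r:otherk}
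Suppose $k$ is not a power of $2$, and let $2^r$ be the largest power of $2$ below $k$. In Lemma~\ref{l:binding}, list the nonzero elements of $(\zz/2)^r$ with repetitions. The same construction then gives groups with $\actdim\gG'=k+1$ and $\actdim\gG\ge k+2^r>3k/2$.
\end{remark}

\section{Direct products}\label{s:products}

For $k\geq 2$ a power of $2$, let $\gG_k$ be the group $\gG$ of part (1) or part (2) of the Main Theorem. Let $\gG_1=F_2$. This fits the same pattern, with $C$ a point and $V=0$.

\begin{theorem}\label{t:products}
Let $k=k_1+\dots+k_j$, where each $k_i$ is a power of $2$. Then $\gG_{k_1}\times\dots\times\gG_{k_j}$ has action dimension $2k$, and it has a finite index subgroup of action dimension at most $k+j$.
\end{theorem}

\begin{proof}
A product of books is a book. The product of the bindings has dimension $k-j$, and the product of the classes $\delta(V_i)$ is nonzero by the K\"unneth Formula. Theorem~\ref{t:lower} gives the lower bound $(k-j)+j+k$. Both upper bounds come from product actions.
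\end{proof}

Using binary expansions, we get for every $k$ a torsion-free group of action dimension $2k$ which is virtually a RAAG of action dimension at most $k+1+\log_2k$. Taking all $k_i=2$, we get a group which is virtually a $3$-manifold group and whose $r^{th}$ power has action dimension $4r$. Baumslag--Solitar groups can behave quite differently.

\begin{theorem}\label{t:bs}
Let $m\ne n$ be positive odd integers and let $B=\langle a,b\mid ba^mb^{-1}=a^n\rangle$. Then $\actdim B=4$ and $\actdim B^r\le3r+2$.
\end{theorem}

\begin{proof}
The first statement is proved in \cite{kk05}. For the second we use the following theorem of Harris \cite{harris} (see also \cite{skopenkov}). Let $K$ be a compact $d$-dimensional polyhedron and let $2N\ge3(d+1)$. Suppose there is a map $\Psi$ to $\rr^N$, defined near the diagonal of $K\times K$, which vanishes only on the diagonal and satisfies $\Psi(y,x)=-\Psi(x,y)$. Then there is a locally injective PL map $K\to\rr^N$. Such a map induces an $N$-dimensional regular neighborhood of $K$, by \cite{lsieb}.

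The group $B$ acts freely and cocompactly on $T\times\rr$, where $T$ is the Bass--Serre tree and the action on $\rr$ is given by $a(x)=x+1$, $b(x)=nx/m$. The quotient is the presentation complex $K_B$. Let $h:T\to\rr$ be the height function, so that $h(ap)=h(p)$ and $h(bp)=h(p)+1$.

The stabilizer of a vertex of $T$ cyclically permutes the ascending edges there, and also the descending edges. Both cycles have odd length, so no element exchanges two of these edges. Hence we can choose $B$-invariant signs $\sigma(e,e')=-\sigma(e',e)$ for the pairs of distinct edges which leave a common vertex $v$ in the same vertical direction. For nearby points $p\in e$ and $p'\in e'$ on such a pair, put
\[
\psi(p,p')=\sigma(e,e')\min\{d(p,v),d(p',v)\}.
\]
Put $\psi=0$ on all other pairs of nearby points. Then $\psi$ is continuous, and if $\psi(p,p')=0$ and $h(p)=h(p')$, then $p=p'$. Define
\[
\Psi\bigl((p,x),(p',x')\bigr)=\Bigl(h(p)-h(p'),\ \psi(p,p'),\ (m/n)^{(h(p)+h(p'))/2}(x-x')\Bigr).
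\]
This map is $B$-invariant and antisymmetric, and it vanishes only on the diagonal. So it descends to a neighborhood of the diagonal in $K_B\times K_B$. Its $r$-fold product is a map of the same kind for $K_B^r$, with values in $\rr^{3r}\subset\rr^{3r+2}$. Since $2(3r+2)\ge3(2r+1)$, Harris's theorem shows that $K_B^r$ is homotopy equivalent to a $(3r+2)$-manifold.
\end{proof}

\end{document}
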